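\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.15in]{geometry}

\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{observation}{Observation}

\title{Complexity of Learning Threshold Networks\\ with One Unrestricted Gate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study distribution-free PAC learning of small threshold networks in which one gate has arbitrary real weights. We show that an intersection of two halfspaces in dimension $d$ can be learned in time $(d/\gamma)^{O(\log(2/\gamma))}$ as soon as \emph{one} of the two has margin $\gamma$. In particular, the intersection of a majority with an arbitrary halfspace can be learned in time $d^{O(\log d)}$, where the best previous bound was $2^{O(\sqrt d)}$. The time remains quasi-polynomial for any Boolean function of one arbitrary halfspace and polylogarithmically many halfspaces of inverse-polynomial margin, even under a weaker notion of margin that covers decision lists. The case of two unrestricted gates remains open.
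\end{abstract}

\noindent\emph{Keywords:} PAC learning, Intersection of Halfspaces, Threshold Network, Margin, Forster Transform

\section{Introduction}

A threshold network with one hidden layer applies a Boolean function to the outputs of several linear threshold gates. With $k+1$ gates it computes
\begin{equation}\label{eq:net}
f(x)=g\big(\sgn(u_1\cdot x),\dots,\sgn(u_k\cdot x),\sgn(v\cdot x)\big),
\end{equation}
where $u_1,\dots,u_k,v\in\Rbb^d$ and $g:\{\pm1\}^{k+1}\to\{\pm1\}$. A learner receives independent examples $(x,f(x))$ from an unknown distribution, and must output some efficiently computable classifier that agrees with $f$ on most new examples. The basic case, in which $k=1$ and $g$ is the AND function, is the intersection of two halfspaces.

A single gate can be learned by linear programming, whatever its weights are \cite{BEHW89}. For two gates, the known bounds fall into two very different ranges, which we review first.

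\paragraph{Complexity of learning without a margin}
Alman, Patel and Servedio \cite{APS26} gave the first algorithm running in time $2^{o(d)}$. It learns any function of $k$ halfspaces in time $2^{\sqrt d(\log d)^{O(k)}}$. For the intersection of two halfspaces, Lu \cite{Lu26} improved this to $2^{O(\sqrt d)}$, which is the best bound known. Both algorithms apply a Forster transform \cite{For02,DTK23} and then search for a spherical cap on which one gate is almost constant.

\paragraph{Learning when every gate has a margin}
Klivans, O'Donnell and Servedio \cite{KOS04} learn functions of a constant number of halfspaces with integer weights of size $W$ on the Boolean cube in time $d^{O(\log W)}$. Klivans and Servedio \cite{KS08} learn the intersection of two halfspaces of margin $\gamma$ in time $\poly(d)\,(1/\gamma)^{O(\log(1/\gamma))}$. Both results use Newman's rational approximation of the sign function \cite{New64}, in the manner of Beigel, Reingold and Spielman \cite{BRS95}, to write the whole network as the sign of a polynomial of low degree. See \cite{PV26} for recent bounds on polyhedra with a margin. All these bounds are governed by the \emph{worst} gate of the network.

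\paragraph{Related literature}
The polynomial representation breaks down as soon as one gate is unrestricted. Sherstov \cite{She13a,She13b} showed that the intersection of a majority with a suitable halfspace needs sign-representing polynomials of degree $d^{\Omega(1)}$. Bun and Juvekar \cite{BJ26} showed that intersections of two general halfspaces cannot be linearly separated in any feature space of dimension $2^{o(d)}$.

If one of two gates has margin $\gamma$ on all examples, one may instead enumerate the possible outputs of the perceptron algorithm for that gate, and fit the other gate by linear programming. This takes time $d^{O(1/\gamma^2)}$ at fixed accuracy, which is of no use for a majority gate.

On the negative side, fitting a network with two gates is NP-hard \cite{BR92}, and so is weakly learning it by a function of a constant number of halfspaces \cite{KS11}. For unrestricted hypotheses, superpolynomial lower bounds are known only when the number of gates grows \cite{KS09,DV21,Tie24}.

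Thus one arbitrary gate is learnable in polynomial time and two majorities are learnable in quasi-polynomial time. For a majority together with an arbitrary gate, to our knowledge, nothing better than $2^{O(\sqrt d)}$ was known. We show that this case is also quasi-polynomial.

\paragraph{Main Contributions}
\begin{itemize}
\item One gate needs no margin: We learn the network \eqref{eq:net} in quasi-polynomial time when $k$ is polylogarithmic, the gates $u_1,\dots,u_k$ have inverse-polynomial margin on most examples, and $v$ and $g$ are arbitrary (Theorem~\ref{thm:main}). For two halfspaces, the running time is therefore governed by the \emph{better} of the two margins. The theorem applies to low-weight gates on the cube (Corollary~\ref{cor:cube}) and to every pair of halfspaces after one of them is slightly perturbed (Corollary~\ref{cor:smooth}).

\item A weaker margin suffices: The time stays quasi-polynomial if the margin is measured against $\sum_j|u_jx_j|$ instead of $\|u\|\,\|x\|$ (Theorem~\ref{thm:rel}). This allows all gates to have weights of exponentially different sizes.
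\end{itemize}

\section{Notation and Definitions}

We write $[k]=\{1,\dots,k\}$ and $\|\cdot\|$ for the Euclidean norm. Logarithms are to base $2$, and $\sgn(0)=+1$. Examples lie in the finite set $X$ of vectors in $\Qbb^d$, $d\ge2$, whose last coordinate is $1$ and whose coordinates have at most $B$ bits. The last coordinate accounts for the thresholds of the gates. The weights are arbitrary real numbers, and time is measured in bit operations.

\begin{definition}[Learning problem]
Let $\Dc$ be a distribution on $X$ and let $f$ be as in \eqref{eq:net}, with $k\ge1$. Given $0<\eps,\delta<1$ and independent examples $(x,f(x))$ with $x\sim\Dc$, an algorithm \emph{learns $f$ under $\Dc$} if, with probability at least $1-\delta$, it outputs a classifier $h$ with $\Pr_{\Dc}[h(x)\ne f(x)]\le\eps$. A time bound also bounds the number of examples and the time to evaluate $h$.
\end{definition}

The learner knows $d$, $B$, $k$ and the margin parameter $\gamma\in(0,1]$ below. It does not know $\Dc$, $g$ or any weight vector. We call $v$ the \emph{free gate}.

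\begin{definition}[Margins]
The \emph{margin} and the \emph{relative margin} of $x$ for $u$ are, respectively,
\[
\frac{|u\cdot x|}{\|u\|\,\|x\|}
\qquad\text{and}\qquad
\frac{|u\cdot x|}{\sum_{j}|u_jx_j|}.
\]
Each is taken to be $0$ if its denominator vanishes.
\end{definition}

By the Cauchy--Schwarz inequality, the relative margin is at least the margin. It can be much larger. For example, give each literal of a decision list its own $0/1$ coordinate, and give the $i$-th rule the weight $\pm4^{-i}$. The relative margin is then at least $1/2$, while the margin may be exponentially small.

\begin{observation}\label{obs:nonzero}
Since $X$ is finite, a small increase in the last coordinate of $v$ changes no value $\sgn(v\cdot x)$. So we may assume that $v\cdot x\ne0$ for all $x\in X$.
\end{observation}

\begin{observation}\label{obs:split}
For every $s\in\{\pm1\}^k$ there is a pair $(\alpha_s,\beta_s)\in\{(\pm1,0),(0,\pm1)\}$ such that $g(s,\tau)=\alpha_s+\beta_s\tau$ for $\tau=\pm1$. That is, once the first $k$ gates are fixed, the label is constant or is the free gate up to sign.
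\end{observation}

A \emph{sample} $S$ is a nonempty multiset of points in the support of $\Dc$, labelled by $y=f(x)$. We write $\E_S$ for the average over $S$. The \emph{correlation} of a function $h$ on $S$ is $\E_S[y\,h(x)]$. Throughout,
\[
\ell=\lceil\log(2/\gamma)\rceil,\qquad\text{so that }\ell\ge1\text{ and }\gamma\ge2^{-\ell}.
\]

\section{Main Results}

\begin{theorem}\label{thm:main}
Suppose that, with probability at least $1-\eps/(32d)$, a point $x\sim\Dc$ has margin at least $\gamma$ for each of $u_1,\dots,u_k$. Then, for arbitrary $v$ and $g$, the network $f$ can be learned under $\Dc$ in time
\[
2^{O\left(k\ell\log d\,+\,k^2\ell^2\log(2k)\right)}\cdot\poly\big(B,1/\eps,\log(1/\delta)\big).
\]
For $k=1$ the first factor is $(d/\gamma)^{O(\log(2/\gamma))}$.
\end{theorem}

The idea of the proof is as follows. A Forster transform gives the free gate a margin, but only on about a $1/d$ fraction of the sample. By Sherstov's lower bound we cannot hope to represent $f$ by the sign of a low-degree polynomial in $x$. We instead construct a polynomial in two normalizations of $x$, the original one and the transformed one, that merely \emph{correlates} with $f$. It has the correct sign wherever no gate is extremely close to zero, and it is negligible in absolute value everywhere else. The learner does not have to find this polynomial: its existence implies that one of a short list of explicit rules correlates with the labels. Boosting completes the argument. The details are in Section~\ref{sec:proof}.

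The next two corollaries are proved in Appendix~\ref{app:cor}.

\begin{corollary}\label{cor:cube}
Let the inputs be Boolean. Suppose that each of $u_1,\dots,u_k$ has integer coordinates whose absolute values sum to at most $W$, where $W\ge1$. Then $f$ can be learned under every distribution in time
\[
2^{O(k^2\log(2k)\log^2(dW))}\cdot\poly\big(1/\eps,\log(1/\delta)\big).
\]
In particular, the intersection of a majority with an arbitrary halfspace is learnable in time $d^{O(\log d)}\poly(1/\eps,\log(1/\delta))$.
\end{corollary}

\begin{corollary}\label{cor:smooth}
Fix any distribution $\Dc$, any unit vector $u_0$ and any $\sigma\in(0,1]$. Let $u=u_0+\sigma\xi$, where $\xi\sim\mathcal N(0,I/d)$. With probability at least $1-\delta$ over $\xi$, every Boolean function of $\sgn(u\cdot x)$ and one arbitrary halfspace can be learned under $\Dc$ in time $2^{O(\log^2(2d/(\eps\delta\sigma)))}\poly(B)$.
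\end{corollary}

A gate has relative margin greater than $\gamma$ at $x$ exactly when its value stays strictly on the same side of zero under every relative error of at most $\gamma$ in the products $u_jx_j$. Our second theorem needs only this kind of numerical stability from the first $k$ gates.

\begin{theorem}\label{thm:rel}
Suppose that every point in the support of $\Dc$ has relative margin at least $\gamma$ for each of $u_1,\dots,u_k$. Then, for arbitrary $v$ and $g$, the network $f$ can be learned under $\Dc$ in time
\[
2^{O\left((k\ell\log(2k)\log d)^2\right)}\cdot\poly\big(B,1/\eps,\log(1/\delta)\big).
\]
\end{theorem}

Here the polynomials that handle the first $k$ gates can vary over exponentially many scales. We absorb this variation into the free gate and apply the Forster transform in a larger feature space. The proof is in Section~\ref{sec:rel}.

\section{One Free Gate Can Be Learned in Quasi-Polynomial Time}\label{sec:proof}

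We first describe the algorithm and reduce its analysis to the existence of a correlated polynomial. We then construct that polynomial from two univariate gadgets.

\subsection{Reduction to a Correlated Polynomial}

We use the algorithmic Forster decomposition of Diakonikolas, Tzamos and Kane \cite[Proposition 7.1]{DTK23}, with tolerance $1/2$, as do \cite{APS26,Lu26}.

\begin{proposition}[\cite{DTK23}]\label{prop:forster}
There is a randomized polynomial-time algorithm that, given a finite multiset of nonzero vectors in $\Qbb^D$, returns the following with at least constant probability: a rational subspace $V$ of some dimension $r\ge1$ that contains at least an $r/D$ fraction of the multiset, and a rational linear isomorphism $F:V\to\Rbb^r$ such that
\begin{equation}\label{eq:iso}
\frac{I}{2r}\ \preceq\ \E\left[\frac{(Fa)(Fa)^{\top}}{\|Fa\|^2}\right]\ \preceq\ \frac{3I}{2r}.
\end{equation}
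The average is over the members $a$ of the multiset that lie in $V$.
\end{proposition}

These conclusions can be checked in rational arithmetic, so repetition makes the failure probability as small as we wish.

\paragraph{The weak learner}
Its parameters are an integer $T\ge1$ and a map $\psi:X\to\Qbb^D\setminus\{0\}$, where $D\ge d$, that is computable in time $\poly(D,B)$. On a sample $S$ it proceeds as follows.
\begin{enumerate}
\item Apply Proposition~\ref{prop:forster} to the vectors $\psi(x)$, $x\in S$. Let $X_V=\{x\in X:\psi(x)\in V\}$, and put
\[
z(x)=\frac{x}{\|x\|},\qquad \varphi(x)=\frac{F\psi(x)}{\|F\psi(x)\|}\quad(x\in X_V).
\]
\item For every $x'\in S\cap X_V$ and all integers $0\le e,j\le T$, form the score
\[
H(x)=\big(z(x)\cdot z(x')\big)^e\big(\varphi(x)\cdot\varphi(x')\big)^j\quad(x\in X_V),
\]
with $H(x)=0$ for $x\notin X_V$.
\item Among the rules $\pm\sgn(H(x)-\tau)$, where $H$ is one of these scores and $\tau$ is a value of $H$ on $S$, return one of largest correlation on $S$.
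\end{enumerate}
The numbers $H(x)|H(x)|$ are rational, and they are ordered in the same way as the numbers $H(x)$. Hence the comparisons in step~3 can be made exactly, and the weak learner runs in time $\poly(|S|,D,T,B)$.

\begin{lemma}\label{lem:visible}
For every unit vector $\zeta\in\Rbb^r$, at least a $1/(4D)$ fraction of $S$ lies in $X_V$ and satisfies $|\zeta\cdot\varphi(x)|\ge1/(2\sqrt D)$.
\end{lemma}

\begin{proof}
Let $\pi$ be the fraction of $S\cap X_V$ on which $|\zeta\cdot\varphi|\ge1/(2\sqrt r)$. Since $|\zeta\cdot\varphi|\le1$, inequality \eqref{eq:iso} gives $1/(2r)\le\pi+1/(4r)$. So $\pi\ge1/(4r)$. Now use $|S\cap X_V|\ge(r/D)|S|$ and $r\le D$.
\end{proof}

\begin{definition}[Test polynomial]
A \emph{product} is a function that vanishes outside $X_V$ and on $X_V$ equals
\[
\prod_{a=1}^{e}\big(\xi_a\cdot z(x)\big)\prod_{a=1}^{j}\big(\zeta_a\cdot\varphi(x)\big),
\qquad e,j\le T,\quad\|\xi_a\|\le1,\quad\|\zeta_a\|\le1.
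\]
A \emph{test polynomial of weight at most $\Lambda$} is a linear combination of products in which the absolute values of the coefficients sum to at most $\Lambda$.
\end{definition}

A test polynomial is used only in the analysis, so it may depend on the unknown network.

\begin{lemma}\label{lem:extract}
If some test polynomial of weight at most $\Lambda$ has correlation at least $\Delta>0$ on $S$, then the weak learner returns a rule of correlation at least $(\Delta/\Lambda)^2$.
\end{lemma}

\begin{lemma}\label{lem:boost}
Let $X_0\subseteq X$ satisfy $\Dc(X_0)\le\eps/(32d)$, and let $\Gamma\in(0,1]$ be known. Suppose that, on every sample of which at most a $1/(8d)$ fraction lies in $X_0$, the weak learner returns a rule of correlation at least $\Gamma$ whenever its first step succeeds. Then $f$ can be learned under $\Dc$ in time $\poly(D,T,B,1/\Gamma,1/\eps,\log(1/\delta))$.
\end{lemma}

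The proofs are in Appendices~\ref{app:extract} and~\ref{app:boost}.

\subsection{Two Gadget Polynomials}

The first gadget is a Newman polynomial \cite{New64}. It separates the two sides of a gate with high accuracy. For integers $m,J\ge1$ let
\[
N(p)=\prod_{j=0}^{J-1}\big(p+2^{-j}\big)^{2m}.
\]

\begin{lemma}\label{lem:sharp}
The coefficients of $N$ are nonnegative. For $0\le p\le1$ the following hold.
\begin{enumerate}
\item[(a)] $0\le N(-p)\le N(p)$ and $p^{2mJ}\le N(p)\le N(1)\le2^{5m}$.
\item[(b)] If $p\ge2^{-J}$, then $N(-p)\le9^{-m}N(p)$.
\item[(c)] If $p\le2^{-J}$, then $N(p)\le2^{-mJ(J-3)}$.
\end{enumerate}
\end{lemma}

The second gadget is for the free gate. It is much less accurate, but each unit of degree covers a factor $\lambda$ in scale. Pairing an accurate approximation with a crude one is in the spirit of Sherstov's characterization of the threshold degree of a conjunction \cite{She13a}. For $\lambda\ge2$ and an integer $K\ge1$ let
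\[
R(t)=\sum_{j=0}^{K}\lambda^{-(K-j)(K-j+1)/2}\,t^j.
\]
Let $R_0$ and $R_1$ be the sums of its terms of even and of odd degree.

\begin{lemma}\label{lem:rough}
For $0\le t\le1$ the following hold.
\begin{enumerate}
\item[(a)] $t^K\le R(t)\le R(1)\le2$.
\item[(b)] If $t\ge\lambda^{-K}$, then $\min\{R_0(t),R_1(t)\}\ge R(t)/(3\lambda)$.
\item[(c)] If $t\le\lambda^{-K}$, then $R(t)\le3\lambda^{-K(K+1)/2}$.
\end{enumerate}
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:gadgets}. In each of them, part~(c) is what makes the points near a hyperplane harmless: the exponent there is \emph{quadratic} in $J$ or $K$, whereas the exponent of the lower bound in part~(a) is linear.

We now combine the gadgets. For $p\in[-1,1]^k$ and $t\in[-1,1]$ define
\[
W_s(p)=\prod_{i=1}^kN(s_ip_i)\quad(s\in\{\pm1\}^k),
\qquad
\Phi(p,t)=\sum_sW_s(p)\big(\alpha_sR_0(t)+\beta_sR_1(t)\big),
\]
with $\alpha_s,\beta_s$ as in Observation~\ref{obs:split}. Let $s^*=(\sgn p_1,\dots,\sgn p_k)$ and $W^*(p)=W_{s^*}(p)=\prod_iN(|p_i|)$. By Lemma~\ref{lem:sharp}(a), $0\le W_s(p)\le W^*(p)$ for every $s$. Therefore
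\begin{equation}\label{eq:crude}
|\Phi(p,t)|\ \le\ R(|t|)\sum_sW_s(p)\ \le\ 2^k\,W^*(p)\,R(|t|).
\end{equation}

\begin{lemma}\label{lem:sign}
Suppose that $9^m\ge12k\lambda$ and that $|p_i|\ge2^{-J}$ for all $i\in[k]$. Then $\sum_sW_s(p)\le2W^*(p)$. If also $|t|\ge\lambda^{-K}$, then
\[
g(s^*,\sgn t)\,\Phi(p,t)\ \ge\ \frac{W^*(p)\,R(|t|)}{6\lambda}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:sharp}(b), and since $k9^{-m}\le1$,
\[
\sum_{s\ne s^*}W_s
=\prod_i\big(N(|p_i|)+N(-|p_i|)\big)-W^*
\le\big((1+9^{-m})^k-1\big)W^*
\le2k9^{-m}W^*
\le\frac{W^*}{6\lambda}.
\]
This gives the first claim. Put $y=g(s^*,\sgn t)$. If $\beta_{s^*}=0$, then $y=\alpha_{s^*}$ and the term $s^*$ of $y\Phi$ equals $W^*R_0(|t|)$. Otherwise $y=\beta_{s^*}\sgn t$, and that term equals $W^*R_1(|t|)$. In both cases it is at least $W^*R(|t|)/(3\lambda)$, by Lemma~\ref{lem:rough}(b). The other terms have total absolute value at most $W^*R(|t|)/(6\lambda)$.
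\end{proof}

\subsection{From the Gadgets to the Complete Network}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put
\[
\kappa=k\ell,\qquad b=\lceil\log(2d)\rceil,\qquad
m=\max\big\{\lceil\log k\rceil+2,\ \lceil b/\kappa\rceil\big\},\qquad \mu=m\kappa^2,
\]
and use the gadgets with $\lambda=2^m$ and $J=K=10\kappa$. Then $b\le m\kappa$. Also $9^m/\lambda\ge4^m\ge16k^2$, so Lemma~\ref{lem:sign} is available. We run the weak learner with $\psi(x)=x$, $D=d$ and $T=2mJk$.

Let $X_0$ be the set of points whose margin is less than $\gamma$ for some $u_i$. Let $S$ be a sample of which at most a $1/(8d)$ fraction lies in $X_0$. Scale each $u_i$ to unit length and put $p_i=u_i\cdot z(x)$. By Observation~\ref{obs:nonzero}, the linear form $x\mapsto v\cdot x$ is nonzero on $V$. So there is a unit vector $\zeta\in\Rbb^r$ such that $v\cdot x$ is a positive multiple of $\zeta\cdot Fx$ on $V$. Put $t=\zeta\cdot\varphi(x)$. On $X_V$ we then have $p\in[-1,1]^k$, $t\in[-1,1]$ and $y=g(s^*,\sgn t)$.

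Define $P(x)=\Phi(p,t)$ on $X_V$, and $P(x)=0$ elsewhere. Every monomial of $\Phi$ has degree at most $2mJk$ in $p$ and at most $K$ in $t$. Hence $P$ is a test polynomial, of weight at most
\[
2^kN(1)^kR(1)\le2^{k+5mk+1}\le2^{7\mu}.
\]
Call a point of $S\cap X_V$ \emph{regular} if $|p_i|\ge2^{-J}$ for all $i$ and $|t|\ge\lambda^{-K}$. We estimate the contributions to $\E_S[yP]$ separately.

\medskip\noindent\textbf{Regular points.}
By Lemma~\ref{lem:sign}, $yP\ge0$ at every regular point. By Lemma~\ref{lem:visible}, a fraction of $S$ of at least
\[
\frac1{4d}-\frac1{8d}\ge2^{-b-2}
\]
lies in $X_V\setminus X_0$ and has $|t|\ge1/(2\sqrt d)$. At these points $|p_i|\ge2^{-\ell}$ for all $i$, and $|t|\ge2^{-b}\ge2^{-m\kappa}$. In particular they are regular. Part~(a) of Lemmas~\ref{lem:sharp} and~\ref{lem:rough} gives
\[
W^*\ge2^{-2mJk\ell}=2^{-20\mu},\qquad R(|t|)\ge2^{-m\kappa K}=2^{-10\mu}.
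\]
So $yP\ge2^{-30\mu-m-3}$ at each of them. The regular points thus contribute at least
\[
2^{-30\mu-m-b-5}\ge2^{-37\mu}.
\]

\medskip\noindent\textbf{Other points of $S\cap X_V$.}
Suppose that $|p_i|<2^{-J}$ for some $i$. Since $J\ge6$, Lemma~\ref{lem:sharp}(c) gives $N(|p_i|)\le2^{-mJ^2/2}=2^{-50\mu}$. Suppose instead that $|t|<\lambda^{-K}$. Then Lemma~\ref{lem:rough}(c) gives $R(|t|)\le3\cdot2^{-50\mu}$. In either case, bound the remaining factors of \eqref{eq:crude} by part~(a) of the two lemmas. This gives
\[
|P|\le2^{k+5mk+2}\,2^{-50\mu}\le2^{-42\mu}.
\]

\medskip
Hence $\E_S[yP]\ge2^{-37\mu}-2^{-42\mu}\ge2^{-38\mu}$. By Lemma~\ref{lem:extract}, the weak learner attains correlation at least $\Gamma=2^{-90\mu}$. Finally,
\[
\mu\le\kappa^2(\log k+3)+b\kappa=O\big(k^2\ell^2\log(2k)+k\ell\log d\big)
\]
and $T\le20\mu$. The theorem follows from Lemma~\ref{lem:boost}.
\end{proof}

\subsection{From Margin to Relative Margin}\label{sec:rel}

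\begin{proof}[Proof of Theorem~\ref{thm:rel}]
Take $\lambda=2$, $J=\ell$ and $m=\lceil\log k\rceil+2$, so that $9^m\ge12k\lambda$. Put $\rho=2mJk$. Write $|x|$ for the vector of absolute values of the coordinates of $x$, and let
\[
\psi(x)=(x,|x|)^{\otimes(\rho+1)},\qquad D=(2d)^{\rho+1},\qquad b=\lceil\log(2D)\rceil.
\]
Take $K=10b$ and $T=K+2$. Let $S$ be any sample.

For $x\in S$ define
\[
E_i(x)=\sum_j|u_{ij}|\,|x_j|>0,\qquad p_i=\frac{u_i\cdot x}{E_i(x)}.
\]
Then $2^{-J}\le|p_i|\le1$ and $\sgn p_i=\sgn(u_i\cdot x)$. The function
\[
\widetilde W_s(x)=\prod_{i=1}^k\prod_{j=0}^{J-1}\big(s_i\,u_i\cdot x+2^{-j}E_i(x)\big)^{2m}
=W_s(p)\prod_{i=1}^kE_i(x)^{2mJ}
\]
is a homogeneous polynomial of degree $\rho$ in $(x,|x|)$. Therefore the three functions
\[
Q=(v\cdot x)\sum_s\widetilde W_s,\qquad
Q_\alpha=(v\cdot x)\sum_s\alpha_s\widetilde W_s,\qquad
Q_\beta=(v\cdot x)\sum_s\beta_s\widetilde W_s
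\]
are linear in $\psi(x)$. On $X_V$ we can write them as $\zeta\cdot F\psi(x)$, $\zeta_\alpha\cdot F\psi(x)$ and $\zeta_\beta\cdot F\psi(x)$. Since $Q$ does not vanish on $S$, we have $\zeta\ne0$. Divide all three vectors by $\|\zeta\|$, and put
\[
t=\zeta\cdot\varphi(x),\qquad t_\alpha=\zeta_\alpha\cdot\varphi(x),\qquad t_\beta=\zeta_\beta\cdot\varphi(x).
\]
On $S\cap X_V$ we have $\sgn t=\sgn(v\cdot x)$ and
\[
t_\alpha=t\,\frac{\sum_s\alpha_sW_s(p)}{\sum_sW_s(p)},\qquad
t_\beta=t\,\frac{\sum_s\beta_sW_s(p)}{\sum_sW_s(p)}.
\]
In particular $|t_\alpha|,|t_\beta|\le|t|$ there. Averaging over $S\cap X_V$ and using both sides of \eqref{eq:iso}, we get
\[
\frac{\|\zeta_\alpha\|^2}{2r}\le\E[t_\alpha^2]\le\E[t^2]\le\frac3{2r}.
\]
So $\|\zeta_\alpha\|\le2$, and in the same way $\|\zeta_\beta\|\le2$. Consequently the function
\[
P=t\,\big(t_\alpha R_0(t)+t_\beta R_1(t)\big)\ \text{ on }X_V,\qquad P=0\ \text{ elsewhere},
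\]
is a test polynomial of weight at most $2R(1)\le4$. On $S\cap X_V$ it satisfies
\[
P=\frac{t^2\,\Phi(p,t)}{\sum_sW_s(p)}.
\]

If $|t|\ge2^{-K}$, then Lemma~\ref{lem:sign} gives $yP\ge t^2R(|t|)/24\ge|t|^{K+2}/24$. By Lemma~\ref{lem:visible}, at least a $2^{-b-1}$ fraction of $S$ lies in $X_V$ and has $|t|\ge2^{-b}$. So the points with $|t|\ge2^{-K}$ contribute at least
\[
2^{-b-1}\,2^{-b(K+2)-5}\ge2^{-19b^2}
\]
to $\E_S[yP]$. If $|t|<2^{-K}$, then \eqref{eq:crude} and Lemma~\ref{lem:rough}(c) give $|P|\le R(|t|)\le3\cdot2^{-50b^2}$.

Hence $\E_S[yP]\ge2^{-20b^2}$. By Lemma~\ref{lem:extract}, the weak learner attains correlation at least $\Gamma=2^{-44b^2}$. Since $b=O(k\ell\log(2k)\log d)$, Lemma~\ref{lem:boost} with $X_0=\emptyset$ completes the proof.
\end{proof}

\section{Discussion}

We have shown that one gate of a small threshold network can be left completely unrestricted without losing quasi-polynomial learnability. This holds although such networks can require sign-representing polynomials of degree $d^{\Omega(1)}$.

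We have not improved the bound $2^{O(\sqrt d)}$ for two unrestricted gates. A Forster transform gives each gate a margin on part of the sample, but the two parts may be disjoint. Our argument needs a part on which both gates have a margin, each in its own normalization. Whether such a part can always be found is the natural next question. It is also open whether the running time can be made polynomial, even for the intersection of two majorities.

\appendix
\section{Proofs of Auxiliary Results}

\subsection{Proof of Lemma \ref{lem:extract}}\label{app:extract}

By the triangle inequality, some product has correlation at least $\Delta/\Lambda$ in absolute value. Let $e$ and $j$ be its numbers of factors of the two kinds, and consider the tensor
\[
M=\E_S\big[y\,\one_{X_V}(x)\,z(x)^{\otimes e}\otimes\varphi(x)^{\otimes j}\big].
\]
The correlation of the product is the inner product of $M$ with
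$\xi_1\otimes\dots\otimes\xi_e\otimes\zeta_1\otimes\dots\otimes\zeta_j$,
a tensor of norm at most $1$. So $\|M\|\ge\Delta/\Lambda$.

Let $H_{x'}$ be the score with exponents $e,j$ and base point $x'$. Expanding the square of the norm gives
\[
\|M\|^2=\E_{(x',y')\sim S}\Big[y'\,\one_{X_V}(x')\,\E_S\big[y\,H_{x'}(x)\big]\Big].
\]
Hence $|\E_S[yH_{x'}]|\ge(\Delta/\Lambda)^2$ for some $x'\in S\cap X_V$.

Since $H_{x'}$ takes values in $[-1,1]$, the mean of $\sgn(H_{x'}(x)-\tau)$ over a uniform $\tau\in[-1,1]$ is $H_{x'}(x)$. So some rule $\pm\sgn(H_{x'}-\tau)$ has correlation at least $(\Delta/\Lambda)^2$. On $S$ this rule agrees with one of the rules tried in step~3. This includes the two constant rules, which arise when $\tau$ is the least value of $H_{x'}$ on $S$. \qed

\subsection{Proof of Lemma \ref{lem:boost}}\label{app:boost}

We use smooth boosting (see \cite{Ser03}), in a form that keeps all weights integral after scaling. Let $\eta=1/\lceil2/(\eps\Gamma)\rceil$, so that $1/\eta$ is an integer and $\eta\le\eps\Gamma/2$. Draw $n$ examples $(x_i,y_i)$, where $n$ is chosen below. By the Chernoff bound, at most an $\eps/(16d)$ fraction of them lie in $X_0$, except with probability $\exp(-n\eps/(96d))$. Assume that this is the case.

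\paragraph{Training error}
Start with $G=0$. In each round let
\[
w_i=\min\big\{1,\max\{0,1-y_iG(x_i)\}\big\},\qquad \bar w=\frac1n\sum_iw_i.
\]
If $\bar w<\eps/2$, stop and output $\sgn G$. Every misclassified example has $w_i=1$, so the training error is less than $\eps/2$.

Otherwise form the sample that contains $w_i/\eta$ copies of the $i$-th example. These multiplicities are integers, and they sum to at most $n/\eta$. The fraction of this sample in $X_0$ is at most $(\eps/(16d))/\bar w\le1/(8d)$. So the weak learner returns a rule $h$ with $\frac1n\sum_iw_iy_ih(x_i)\ge\bar w\Gamma\ge\eta$. Replace $G$ by $G+\eta h$.

To bound the number of rounds, let
\[
L(s)=\begin{cases}\frac12-s& s\le0,\\ \frac12(1-s)^2&0\le s\le1,\\ 0&s\ge1.\end{cases}
\]
Then $L'$ is $1$-Lipschitz and $w_i=-L'(y_iG(x_i))$. So each round decreases $\frac1n\sum_iL(y_iG(x_i))$ by at least $\eta^2-\eta^2/2$. This average starts at $1/2$ and is nonnegative, so there are at most $\eta^{-2}$ rounds. Repeating the first step of the weak learner $O(\log(2/(\eta\delta)))$ times per round makes its total failure probability at most $\delta/3$.

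\paragraph{Generalization}
A rule is specified by $e$, $j$, a sign and $O(D^2)$ real parameters. These are a matrix $C$ with kernel $V$, a matrix extending $F$, the vectors $x'$ and $\omega=F\psi(x')$, and the number $\tau'=\tau|\tau|$. For a fixed point $x$ put
\[
A_1=(x\cdot x')^e\,(F\psi(x)\cdot\omega)^j,\qquad
A_2=\big(\|x\|^2\|x'\|^2\big)^e\big(\|F\psi(x)\|^2\|\omega\|^2\big)^j.
\]
On $X_V$ we have $H|H|=A_1|A_1|/A_2$. So the value of the rule at $x$ is determined by the signs, in $\{-,0,+\}$, of
\[
\|C\psi(x)\|^2,\qquad\tau',\qquad A_1,\qquad A_1^2-\tau'A_2,\qquad A_1^2+\tau'A_2.
\]
These are polynomials of degree at most $6T+1$ in the parameters.

By Warren's bound, in the form of \cite[Corollary 2.1]{GJ95}, $q$ polynomials of degree at most $\theta$ in $\nu\le q$ real variables have at most $O(\theta q/\nu)^{\nu}$ sign vectors. Hence the rules induce at most $(2Tn)^{O(D^2)}$ labellings of any $2n$ points. Votes of at most $\eta^{-2}$ rules induce at most $(2Tn)^{O(D^2/\eta^2)}$ labellings. By the Vapnik--Chervonenkis inequality, the probability that the true error and the training error of some such vote differ by more than $\eps/2$ is at most
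\[
4\,(2Tn)^{O(D^2/\eta^2)}\exp(-n\eps^2/32).
\]
For a suitable $n=\poly(D,T,1/\eta,\log(1/\delta))$, both this bound and the Chernoff bound above are at most $\delta/3$. The output then has error at most $\eps$ with probability at least $1-\delta$, and the time bound follows. \qed

\subsection{Proofs of Lemmas \ref{lem:sharp} and \ref{lem:rough}}\label{app:gadgets}

\begin{proof}[Proof of Lemma~\ref{lem:sharp}]
(a) The exponent $2m$ is even, $|2^{-j}-p|\le2^{-j}+p$, and $p\le p+2^{-j}$. Also
\[
\prod_{j\ge0}(1+2^{-j})\le2\exp(1),
\]
and the square of the right-hand side is less than $32$.

(b) Choose $0\le j\le J-1$ with $2^{-j-1}\le p\le2^{-j}$. For this $j$ we have $|2^{-j}-p|\le(2^{-j}+p)/3$. For every other $j$ the corresponding ratio is at most $1$.

(c) Here $p+2^{-j}\le2^{1-j}$ for every $j\le J-1$, so $N(p)\le2^{2mJ-mJ(J-1)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rough}]
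Let $a_j$ be the term of degree $j$ in $R(t)$. Then $a_{j+1}=\rho_ja_j$, where $\rho_j=t\lambda^{K-j}$ for $0\le j<K$.

(a) The leading coefficient is $1$, and $R(1)\le\sum_{i\ge0}2^{-i(i+1)/2}\le2$.

(b) We claim that every $a_j$ is at most $\lambda$ times one of its neighbours $a_{j\pm1}$.
\begin{itemize}
\item If $j<K$ and $\rho_j\ge1/\lambda$, then $a_j\le\lambda a_{j+1}$. This covers $j=0$, because $\rho_0\ge1$.
\item If $0<j<K$ and $\rho_j<1/\lambda$, then $\rho_{j-1}=\lambda\rho_j<1$, so $a_j\le a_{j-1}$.
\item If $j=K$, then $\rho_{K-1}\le\lambda$, so $a_K\le\lambda a_{K-1}$.
\end{itemize}
Neighbours have opposite parity, and each term has at most two neighbours. Therefore $R_1\le2\lambda R_0$ and $R_0\le2\lambda R_1$. Thus $R\le(1+2\lambda)\min\{R_0,R_1\}\le3\lambda\min\{R_0,R_1\}$.

(c) Here $\rho_j\le\lambda^{-j}$, so $a_j\le a_0\lambda^{-j(j-1)/2}\le a_0\,2^{-(j-1)}$ for $j\ge1$. Hence $R(t)\le3a_0=3\lambda^{-K(K+1)/2}$.
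\end{proof}

\subsection{Proofs of Corollaries \ref{cor:cube} and \ref{cor:smooth}}\label{app:cor}

\begin{proof}[Proof of Corollary~\ref{cor:cube}]
Add $1/2$ to the last coordinate of each $u_i$. Since $u_i\cdot x$ was an integer and $\sgn(0)=+1$, no gate changes its value. Now $|u_i\cdot x|\ge1/2$, $\|u_i\|\le2W$ and $\|x\|\le\sqrt d$. So Theorem~\ref{thm:main} applies with $\gamma=1/(4W\sqrt d)$. For a majority gate, $W=O(d)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:smooth}]
Let $a=\eps\delta\sigma/(64d^{3/2})$. For fixed $x$, the variable $u\cdot z(x)$ is normal with variance $\sigma^2/d$. Hence
\[
\Pr_\xi\big[|u\cdot z(x)|<a\big]\le\frac{a\sqrt d}{\sigma}=\frac{\eps\delta}{64d}.
\]
By Markov's inequality, the set $\{x:|u\cdot z(x)|<a\}$ has $\Dc$-measure at most $\eps/(32d)$, except with probability $\delta/2$. Since $\E\|\xi\|^2=1$, we also have $\|u\|\le1+\sqrt{2/\delta}$, except with probability $\delta/2$. When both events hold, Theorem~\ref{thm:main} applies with $k=1$ and $\gamma=a/(1+\sqrt{2/\delta})$.
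\end{proof}

\begin{thebibliography}{99}

\bibitem{APS26} J.~Alman, S.~Patel, R.~A.~Servedio, Learning functions of halfspaces, STOC 2026; arXiv:2603.08700.

\bibitem{BRS95} R.~Beigel, N.~Reingold, D.~Spielman, PP is closed under intersection, J.~Comput. Syst. Sci. 50 (1995).

\bibitem{BR92} A.~Blum, R.~L.~Rivest, Training a 3-node neural network is NP-complete, Neural Networks 5 (1992).

\bibitem{BEHW89} A.~Blumer, A.~Ehrenfeucht, D.~Haussler, M.~K.~Warmuth, Learnability and the Vapnik--Chervonenkis dimension, J.~ACM 36 (1989).

\bibitem{BJ26} M.~Bun, M.~Juvekar, UPP$^{\mathrm{cc}}$ is not closed under intersection, arXiv:2610.37634 (2026).

\bibitem{DV21} A.~Daniely, G.~Vardi, From local pseudorandom generators to hardness of learning, COLT 2021; arXiv:2101.08303.

\bibitem{DTK23} I.~Diakonikolas, C.~Tzamos, D.~M.~Kane, A strongly polynomial algorithm for approximate Forster transforms and its application to halfspace learning, STOC 2023; arXiv:2212.03008.

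\bibitem{For02} J.~Forster, A linear lower bound on the unbounded error probabilistic communication complexity, J.~Comput. Syst. Sci. 65 (2002).

\bibitem{GJ95} P.~W.~Goldberg, M.~R.~Jerrum, Bounding the Vapnik--Chervonenkis dimension of concept classes parameterized by real numbers, Machine Learning 18 (1995).

\bibitem{KS11} S.~Khot, R.~Saket, On the hardness of learning intersections of two halfspaces, J.~Comput. Syst. Sci. 77 (2011).

\bibitem{KOS04} A.~R.~Klivans, R.~O'Donnell, R.~A.~Servedio, Learning intersections and thresholds of halfspaces, J.~Comput. Syst. Sci. 68 (2004).

\bibitem{KS08} A.~R.~Klivans, R.~A.~Servedio, Learning intersections of halfspaces with a margin, J.~Comput. Syst. Sci. 74 (2008).

\bibitem{KS09} A.~R.~Klivans, A.~A.~Sherstov, Cryptographic hardness for learning intersections of halfspaces, J.~Comput. Syst. Sci. 75 (2009).

\bibitem{Lu26} S.~Lu, Learning intersections of two halfspaces, arXiv:2612.19653 (2026).

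\bibitem{New64} D.~J.~Newman, Rational approximation to $|x|$, Michigan Math.~J. 11 (1964).

\bibitem{PV26} S.~Patel, S.~Vempala, Tight bounds for learning polyhedra with a margin, arXiv:2604.14614 (2026).

\bibitem{Ser03} R.~A.~Servedio, Smooth boosting and learning with malicious noise, J.~Mach. Learn. Res. 4 (2003).

\bibitem{She13a} A.~A.~Sherstov, The intersection of two halfspaces has high threshold degree, SIAM J.~Comput. 42 (2013); arXiv:0910.1862.

\bibitem{She13b} A.~A.~Sherstov, Optimal bounds for sign-representing the intersection of two halfspaces by polynomials, Combinatorica 33 (2013); arXiv:0910.4224.

\bibitem{Tie24} S.~Tiegel, Improved hardness results for learning intersections of halfspaces, COLT 2024; arXiv:2402.15995.

\end{thebibliography}

\end{document}
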